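\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Tracy--Widom fluctuations for a lattice polymer]{Scaling exponents and Tracy--Widom fluctuations for a lattice polymer at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The directed polymer of Huse and Henley is a positive temperature form of first-passage percolation on $\zz^2$. This article proves that its free energy converges to the directed landscape, at every temperature and in every direction, whenever the i.i.d.\ weights have a log-concave density with bounded support. In particular the fluctuations follow the Tracy--Widom law, and the fluctuation and wandering exponents exist and equal $1/3$ and $2/3$. Nothing is assumed about the limit shape.
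\end{abstract}
\maketitle

\section{Introduction}

Attach i.i.d.\ weights $\omega(t,x)$ to the points of $\zz^2$ and fix $J>0$. A path from $x$ at time $s$ to $y$ at time $t$ is a sequence of integers $x=\gamma_s,\gamma_{s+1},\ldots,\gamma_t=y$. Define
\[
Z(x,s;y,t):=\sum_\gamma\exp\sum_{i=s+1}^t\bigl(\omega(i,\gamma_i)-J|\gamma_i-\gamma_{i-1}|\bigr),\qquad L:=\log Z.
\]
The \emph{polymer} is a path drawn with probability proportional to its term in this sum. This is the solid-on-solid model of Huse and Henley \cite{hh}, with the inverse temperature absorbed into $\omega$ and $J$. Its zero temperature limit is first-passage percolation on $\zz^2$ with i.i.d.\ horizontal edges, constant vertical edges and no steps to the left.

The fluctuation exponent $\chi$ and the wandering exponent $\xi$ are meant to describe, for paths of duration $n$, the size $n^\chi$ of the fluctuations of $L$ and the distance $n^\xi$ of the polymer from a straight line. The prediction of \cite{hh,kpz} is that $\chi=1/3$ and $\xi=2/3$ for all reasonable weights. The modern form of the conjecture asserts that the rescaled field $L$ converges to the directed landscape $\cl^*$ of Dauvergne, Ortmann and Vir\'ag \cite{dov}, whose one-point law is the GUE Tracy--Widom distribution.

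For general weights much less has been available. Chatterjee \cite{ch} proved the relation $\chi=2\xi-1$ for first-passage percolation, and Auffinger and Damron \cite{ad} proved it for polymers. Both results assume that the exponents exist. For rotationally invariant continuum models the bound $\chi<1/2$ was recently obtained in \cite{bss,ab}. On the lattice there has been progress on the regularity of the limit shape \cite{oa,jrs}, but it gives no bound on the curvature. Tracy--Widom limits are known for exactly solvable weights, as in \cite{bdj,jo,bcr}. Comparison with solvable models reaches general weights when the temperature tends to infinity with $n$ \cite{akq}. The discussion in \cite{dz} describes the remaining problem.

The theorem below settles the conjecture for the above model, for a class of weights that includes all uniform and truncated Gaussian laws. For $|p|<J$ let
\[
f^p_{s,t}(x):=\log\sum_yZ(x,s;y,t)e^{p(y-x)},\qquad H_t(p):=\ee f^p_{0,t}(0).
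\]
By Jensen's inequality $H_t$ is superadditive in $t$, so $H:=\lim H_t/t=\sup H_t/t$ exists. It is convex and tends to infinity at $\pm J$. Given $p$, write
\[
\hat L(x,s;y,t):=L(x,s;y,t)+p(y-x)-H(p)(t-s).
\]
Real arguments are always rounded to integers.

\begin{thm}\label{main}
Let $J>0$, and suppose that the weights have a log-concave density with bounded support. Then $H$ is strictly convex and continuously differentiable. Take any $v\in\rr$ and let $p$ solve $H'(p)=v$. There are sequences $a_n$ and $b_n\asymp a_n^2$, regularly varying with indices $1/3$ and $2/3$, such that
\[
a_n^{-1}\hat L(vns+b_nx,ns;\,vnt+b_ny,nt)\longrightarrow\cl^*(x,s;y,t)
\]
in law, uniformly on compact subsets of $\{s<t\}$.
\end{thm}

\begin{cor}\label{tw}
The variable $a_n^{-1}\hat L(0,0;vn,n)$ converges, with all its moments, to the GUE Tracy--Widom law. If $X$ is the polymer between these endpoints, then $\ee\max_t|X_t-vt|\asymp b_n$. In particular $\chi=1/3$ and $\xi=2/3$ in every direction.
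\end{cor}

The model has no small parameter, no known explicit invariant measure, and no rotation or shear symmetry that would determine $H$. I do not prove that the slowly varying factor $a_n/n^{1/3}$ converges, and I do not treat zero temperature.

Section \ref{sketch} outlines the argument and Section \ref{prelim} collects tools. Section \ref{stein} contains the basic identity. Sections \ref{apriori}--\ref{coal} derive estimates from it, Section \ref{brown} shows that the stationary profile becomes Brownian, and Section \ref{final} identifies the limit.

\section{Proof sketch}\label{sketch}

Cut the lattice at some time and glue it back, shifting by one unit the part above height $k$. As $k$ runs through $\zz$, the partition functions from several starting points trace a polygon. Now move the cut forward in time. Passing a row of weights does not change the expected integral of a differential form along the polygon. Passing a step of the walk changes the polygon by triangles. These all have the same orientation, and their areas are probabilities that two polymers first meet there, multiplied by a bounded \emph{mark} $\kappa$. Stokes' theorem then gives a Stein identity for the increments of the free energy. It is a lattice analogue of the identity of Gu and Quastel \cite{gq} for the KPZ equation, in which the mark is constant.

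The identity shows that increments over distance $r$ have size $\sqrt r$. From this we deduce that the measure $H''$ is doubling. This replaces the usual curvature assumption and gives tightness.

Next we show that the mark is asymptotically independent of everything macroscopic. At most scales around the meeting point there is a fixed chance that both polymers are forced through narrow corridors, so that the past is forgotten. The idea is related to the constructions of incipient infinite clusters in \cite{ke,gps}. The difficulty is that the two corridors must be balanced to a precision $\Delta$ which may be tiny. Log-concavity shows that this costs a factor of order $\Delta$, and that the meeting itself costs as much. The Stein identity now says that the stationary profile is Brownian in the limit.

Finally, Brownian invariance forces the rescaled $H$ to be quadratic, and it determines how a Brownian bridge evolves for a short time. This lets us exchange our limit for $\cl^*$ one thin slab at a time. The exchange follows the strategy of Dauvergne and Zhang \cite{dz}, whose theorem completes the proof.

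\section{Preliminaries}\label{prelim}

Constants $c,C$ depend on $J$ and the law of the weights, and are uniform for slopes $p$ in compact subsets of $(-J,J)$. The notation $O(r^{-\infty})$ means $O(r^{-k})$ for every $k$, and $O(\eta^\infty)$ is used likewise as $\eta\to0$. Brackets $\av\cdot$ denote averages over polymers in a fixed environment. The symbols $\pp$ and $\ee$ include these averages.

A polymer has \emph{data} $(F,\tilde F)$ if its endpoints are free and are weighted by $e^{F(\gamma_s)+\tilde F(\gamma_t)}$. The polymer associated with $f^p$ is called \emph{flat}. The \emph{free energy} of a set of paths is the logarithm of their total weight. It is convex and increasing in $\omega$, and it changes by $O(1)$ when one row of $\omega$ is changed. We use Harris' inequality, and Pr\'ekopa's theorem that marginals of log-concave functions are log-concave.

The function $L$ is Lipschitz in $x$ and $y$. Its law is invariant under time reversal, up to $O(1)$. With $\rho_\pm:=e^{-J\pm p}$,
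\[
e^{-J|k|+pk}=(1-\rho_+\rho_-)\sum_{a,b\ge0,\ a-b=k}\rho_+^a\rho_-^b.
\]
So one unit of time can be drawn as three layers of a planar network: a column in which the path runs up, a column in which it runs down, and the row of weights. Paths that cross share a vertex, and their tails can be exchanged there. It follows that polymers are stochastically increasing in their endpoints, and that
\begin{equation}\label{tp}
L(x,s;y,t)+L(x',s;y',t)\ge L(x,s;y',t)+L(x',s;y,t)\quad(x\le x',\ y\le y').
\end{equation}
A \emph{pair} consists of two conditionally independent polymers $X,Y$, started at points $x<y$, with the same terminal data. Let $\tau$ be the step in which they first share a vertex. They are exchangeable afterwards, so
\begin{equation}\label{meet}
\av{\tau>t}=\av{X_t<Y_t}-\av{X_t>Y_t},
\end{equation}
and this bounds the total variation distance between their laws from time $t$ on.

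The next lemma plays the role that Ehrhard's inequality \cite{eh} plays for Gaussian weights.

\begin{lmm}\label{reflect}
Let $f$ be the free energy of a finite set of paths. If $\pp(f\ge a)\ge1/2$ and $\pp(f\le b)\ge\ve$, then $\pp(f\ge2a-b-C_\ve)\ge c_\ve$.
\end{lmm}
\begin{proof}
Let $\psi(r):=1/(1+e^{\lambda(r-b)})$, with $\lambda$ a small constant. Let $\omega^-$ have law proportional to $\psi(f)\,d\pp$. Its relative entropy is at most $\log(2/\ve)$, and $f(\omega^-)\le b+C_\ve$ with probability at least $3/4$.

Sample $\omega^-$ site by site. The derivative of $\psi(f)$ in one weight is nonpositive, is at most $\lambda\psi(f)$ in size, and changes by a bounded factor as that weight varies. So if the conditional density at site $z$ is $1+r_z$ and $\delta_z:=\|r_z\|_\infty$, then $\delta_z\le C\lambda$ and the conditional entropy is at least $c\delta_z^2$. Hence $\ee\sum\delta_z^2\le C_\ve$.

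Let $Q$ be the quantile function of the weights. Use independent uniform variables $u_z$ to sample both $\omega_z=Q(u_z)$ and $\omega_z^-$, which is then at least $Q(u_z-4\delta_zu_z(1-u_z))$. Put $\omega^+_z:=Q(u_z+16\delta_zu_z(1-u_z))$. By log-concavity $1/Q'$ is concave, so $Q'$ varies by a factor of at most $3$ between these arguments. Thus $\omega^++\omega^-\ge2\omega$, and $f(\omega^+)\ge2f(\omega)-f(\omega^-)$. The right side is at least $2a-b-C_\ve$ with probability at least $1/4$. The relative entropy of $\omega^+$ is at most $C\,\ee\sum\delta_z^2$, and the claim follows.
\end{proof}

\section{A Stein identity}\label{stein}

Fix $p$ and a horizon $N$, and write $G_x:=f^p_{0,N}(x)$.

\begin{prop}\label{ibp}
The pair started at $x$ and $y$ has a mark $\kappa_{xy}\in[0,C]$, depending on the weights and on the first common vertex, with the following property. Let $\mathbf G:=(G_{y_1},\ldots,G_{y_d})$ and $y_j':=y_j-1_{\{y_j>x\}}$. For smooth $\Phi$,
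\begin{equation}\label{steineq}
\ee[(G_{x+1}-G_x)\Phi(\mathbf G)]=\sum_j\sgn(y'_j-x)\,\ee[\kappa_{xy_j'}\,\partial_j\Phi(\mathbf G+O(1))]+\mathcal E_x.
\end{equation}
Here $\mathcal E_x=0$ unless some $y_j'$ equals $x$, and $|\mathcal E_x|\le C\,\ee\sup|\nabla\Phi(\mathbf G+O(1))|$. Moreover, if $S$ is a function of the weights that changes by $O(1)$ when one row is changed, then
\begin{equation}\label{marklow}
\ee[\kappa_{xy}e^S]\ge c\,\ee[1_{\{\tau\le N\}}e^S].
\end{equation}
\end{prop}
\begin{proof}
Use the sources $x,y_1',\ldots,y_d'$, numbered $0,\ldots,d$. A cut is a gap between two consecutive layers. At a cut, let $\bZ_k\in\rr^{d+1}$ list the weights of the paths from the sources to height $k$. Let $\tilde Z_k$ be the weight of the paths from there to time $N$. The ratios $\tilde Z_{k+1}/\tilde Z_k$ lie in $[1/C,C]$. Define
\[
\bW_k:=\sum_{i\le k}\tilde Z_i\bZ_i+\sum_{i>k}\tilde Z_{i+1}\bZ_i,\qquad\text{so that}\qquad\bW_k-\bW_{k-1}=(\tilde Z_k-\tilde Z_{k+1})\bZ_k.
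\]
Each $\bW_k$ is comparable, coordinatewise, to the vector $\bW_\infty=(W^0,\ldots,W^d)$ of partition functions. Let $\Gamma$ be the polygon with these vertices, and let $\alpha:=\Phi(\log w_1,\ldots,\log w_d)\,d\log w_0$.

At the last cut $\tilde Z\equiv1$, so $\Gamma$ is a point. At the first cut $w_0$ moves only along the edge $k=x$. On that edge $\log w_j=G_{y_j}$ unless $y'_j=x$. So $-\ee\int_\Gamma\alpha$ is the left side of \eqref{steineq}, up to the error $\mathcal E_x$.

Move the cut across a row of weights. The $k$th edge of $\Gamma$ lies on a line with direction $\bZ_k$. The integral of $\alpha$ along it is the difference of a primitive on that line at two points. The line and either one of the two points are functions of distinct weights of the row, and moving the cut only relabels these weights. Hence $\ee\int_\Gamma\alpha$ does not change.

Now move the cut across an upward column, with $\rho=\rho_+$. Denote the forward and backward weights by $(\bZ,\tilde Y)$ before the column and by $(\bY,\tilde Z)$ after it. Then $\bZ_k=\bY_k-\rho\bY_{k-1}$ and $\tilde Z_k=\tilde Y_k-\rho\tilde Y_{k+1}$. With $d_k:=\tilde Y_k-\tilde Y_{k+1}$, the old edges are $-\rho d_k\bY_{k-1}+d_k\bY_k$ and the new edges are $d_k\bY_k-\rho d_{k+1}\bY_k$. So the new polygon minus the old one is the sum of the boundaries of triangles $T_k$ with successive sides $-\rho d_k\bY_{k-1}$ and $d_k\bY_k$.

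Suppose that $y_j'>x$, and let $D_k:=Y^0_{k-1}Y^j_k-Y^0_kY^j_{k-1}$. The signed area of $T_k$ in the $(w_j,w_0)$ plane is $\rho d_k^2D_k/2$. By the Lindstr\"om--Gessel--Viennot lemma, the pair from $x$ and $y_j'$ first meets at vertex $k$ of the column with probability $\rho D_k\tilde Y_k^2/(W^0W^j)$. Therefore $\int_{T_k}d\log w_j\wedge d\log w_0$ equals this probability times
\begin{equation}\label{mark}
\kappa:=\frac12\Bigl(1-\frac{\tilde Y_{k+1}}{\tilde Y_k}\Bigr)^2\times\Bigl(\text{average over $T_k$ of }\frac{W^0W^j}{w_0w_j}\Bigr).
\end{equation}
The sign is reversed if $y'_j<x$. For a downward column the sides are $d_k\bY_k$ and $-\rho_-d_k\bY_{k+1}$, and we get the same formula with the same sign. Set $\kappa=0$ if there is no meeting. Stokes' theorem gives \eqref{steineq}.

It remains to prove \eqref{marklow}. We have $\kappa\asymp(1-r)^2$, where $r=\tilde Y_{k+1}/\tilde Y_k$. In the downward column of step $i$ we have $r=\rho_-+ue^{\omega(i,k+1)}$, with $u$ not depending on $\omega(i,k+1)$. So $(1-r)^2$ has conditional mean at least $c$ given the other weights. Varying $\omega(i,k+1)$ changes the meeting probability and $e^S$ by bounded factors. This handles meetings in downward columns. In an upward column, either $r\ge(1+1/\rho_+)/2$, so that $\kappa\ge c$, or else $\tilde Z_k\ge c\tilde Y_k$. In the second case the meeting probability is at most $C$ times the one at vertex $k-1$ of the next downward column.
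\end{proof}

The meeting time is tight, uniformly in $N$. Indeed, translation invariance and exchangeability give $\ee[(Y_t-X_t)1_{\{\tau>t\}}]=y-x$. From distance $m$ the pair meets in one step with probability at least $c^m$, since the two transition laws have density ratio at least $e^{-2Jm}$. So $\pp(\tau>2t)\le(1-c^m)^t+2(y-x)/m$ for $2t\le N$.

Take $\Phi=e^{\lambda(G_r-G_0)}$ with $|\lambda|\le1$, sum \eqref{steineq} over $0\le x<r$, and integrate in $\lambda$. This gives
\begin{equation}\label{subg}
\ee e^{\lambda(G_r-G_0)}\le e^{C\lambda^2r}.
\end{equation}
For $|\lambda|>1$ the same bound follows from the Lipschitz property.

As in \cite{dh}, choose $N$ uniformly from $\{1,\ldots,N'\}$, and take a weak subsequential limit of $f^p_{t,N}(x)+px-f^p_{0,N}(0)$ jointly with $\omega$, as $N'\to\infty$. By \eqref{subg} the limit is a field $B^p(t,x)$, with stationary increments, such that
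\[
e^{B^p(s,x)}=\sum_yZ(x,s;y,t)e^{B^p(t,y)},\qquad\ee[B^p(s,x)-B^p(t,y)]=p(x-y)+H(p)(t-s).
\]
Its increments at times $\ge t$, together with the later weights, are independent of the weights at times $\le t$. Since $\tau$ is tight, Proposition \ref{ibp} and \eqref{subg} hold for $G_x=B^p(0,x)-px$, functions $\Phi$ of its increments, and pairs with terminal data $B^p$. Now \eqref{marklow} also gives $\ee e^{\lambda(G_r-G_0)}\ge e^{c\lambda^2r}$ for $|\lambda|\le1$ and large $r$. By the Paley--Zygmund inequality, for every $A$ and all large $r$,
\begin{equation}\label{pz}
\pp\bigl(\pm(G_r-G_0)\ge A\sqrt r\bigr)\ge c_A.
\end{equation}

\begin{lmm}\label{markcont}
Consider two pairs in the same environment, whose laws on $[s,t]$ are within $\ve$ in total variation. Suppose that $\av{s<\tau\le t-3}\ge1-\ve$ for the first pair. Then this holds with $C\ve$ for the second pair, and the two values of $\av\kappa$ differ by at most $C\ve$. Up to $o(1)$, the same is true if the slopes differ by $o(1)$, or if the environments differ only at sites whose distance from the paths tends to infinity.
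\end{lmm}
\begin{proof}
The first claim follows from \eqref{meet}. Consider a ratio $r_k=\tilde Z_{k+1}/\tilde Z_k$ at a cut. It is the conditional expectation, given that the path is at $k$, of a bounded function of the position two steps later. This function is the ratio of the weights of reaching that position from $k+1$ and from $k$, and it depends on distant weights only through exponentially small terms. So the ratios for the two pairs differ by at most $C\ve$ in mean, at the position of either path at any stopping time. The coordinates of $\bW_k/\bW_\infty$ have the form $\av{1_{\{X\le k\}}+r_X1_{\{X>k\}}}$, so they too differ by at most $C\ve$. Now use \eqref{mark}.
\end{proof}

\section{A priori bounds}\label{apriori}

Let $\mu$ be the measure $H''$, and let $e_t(p):=tH(p)-H_t(p)\ge0$. Write $\nabla^2_\delta g(p):=g(p+\delta)+g(p-\delta)-2g(p)$. Put $\hat B(y):=B^p(t,y)-py$, and let $X$ be the flat polymer on $[0,t]$. For any integrable $\zeta$ independent of the increments of $\hat B$,
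\begin{equation}\label{gap}
e_t(p)=\ee\log\av{e^{\hat B(X_t)-\hat B(\zeta)}}.
\end{equation}
Take $\zeta=\av{X_t}$. By \eqref{subg} and chaining, $\sup_y(\hat B(y)-\hat B(\zeta)-\delta|y-\zeta|)$ has mean at most $C/\delta$. Hence
\begin{equation}\label{gap1}
e_t(p)\le C/\delta+\nabla^2_\delta H_t(p).
\end{equation}
By convexity $4\nabla^2_\delta H_t\le\nabla^2_{4\delta}H_t\le t\nabla^2_{4\delta}H+2e_t$, and so
\begin{equation}\label{gap2}
e_t(p)\le C/\delta+t\nabla^2_{4\delta}H(p).
\end{equation}

Now let $\sigma$ be large and $\ell:=\sigma^2$. Take for $\zeta$ a sample of $X_t$. The logarithm $V$ in \eqref{gap} then satisfies $\ee e^{-V}=1$, so its negative part has mean at most $1$. Keeping one term of the average and using \eqref{pz}, we obtain
\begin{equation}\label{star}
\pp\bigl(\exists y:|y-X_t|\ge\ell,\ \hat L(0,0;y,t)\ge f^p_{0,t}(0)-tH(p)-A\sigma\bigr)\ge\ve\ \Longrightarrow\ e_t(p)\ge c_{A,\ve}\,\sigma.
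\end{equation}

Fix a subgradient $v$ of $H$ at $p$. For a point $x$ at time $s$ write $\bar x:=x-vs$. Define
\[
\phi^\theta_{s,t}(x):=\log\sum_y\exp\bigl(\hat L(x,s;y,t)+\theta(\bar y-\bar x)/\sigma\bigr).
\]
This is the flat free energy of slope $p+\theta/\sigma$, recentered.

\begin{lmm}\label{self}
Let $\Theta\ge1/4$, $M\ge1$ and $n\le\ell^3$. Suppose that for all $t\le n$ and $|\theta|\le2\Theta$, the mean or a median of $\phi^\theta_{0,t}(0)$ lies in $[-M\sigma,M\sigma]$. Then for $t\le n$, $|\theta|\le\Theta$ and every $k$,
\[
\|\phi^\theta_{0,t}(0)\|_k+\Bigl\|\sup_{0\le s\le s'\le n}\sup_x\bigl(\phi^\theta_{s,s'}(x)-|\bar x|/\sigma\bigr)\Bigr\|_k\le C_kM\sigma,
\]
and the corresponding flat polymer satisfies $\|\max_{s\le t}|\bar X_s|\|_k\le C_kM^2\ell$.
\end{lmm}
\begin{proof}
For $\Theta'\le2\Theta$ let $W=W(\Theta')$ be $M^2$ plus the supremum of $\|\max_s|\bar X_s|\|_k/\ell$ over $t\le n$ and $|\theta|\le\Theta'$. It is finite. Fix such a $\theta$ and omit it from the notation.

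Restrict the paths in $\phi_{0,t}(0)$ and $\phi_{0,t}(3\lambda W\ell)$ to strips of half-width $\lambda W\ell$. The restricted variables are independent. They are within $\log2$ of the original ones, except with probability $C\lambda^{-k}$. By \eqref{subg}, $\phi_{0,t}(0)$ is therefore within $\lambda^{2/3}\sqrt W\sigma$ of its median, except with probability $C\lambda^{-k}$. So $\|\phi_{0,t}(0)\|_k\le C\sqrt W\sigma$.

Let $\ve:=W^{-1/2}$ and $\Phi(s,t):=\log\sum_x\exp(\phi_{s,t}(x)-\ve|\bar x|/\sigma)$. By \eqref{subg}, $\|\Phi(0,n)\|_k\le C\sqrt W\sigma$. Split the paths in $\Phi(0,n)$ at times $s$ and $t$. The two outer pieces give flat free energies, one of them reversed in time. Moving the penalty from time $0$ to time $s$ costs at most $C\ve W\sigma$ in mean. So by Jensen's inequality,
\[
\ee[\Phi(0,n)\mid\text{weights in }(s,t]]\ge\Phi(s,t)-C\sqrt W\sigma.
\]
Doob's inequality, applied in $s$ and in $t$, shows that $S:=\sup_{s,t}\Phi(s,t)$ satisfies $\|S\|_k\le C\sqrt W\sigma$.

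Let $|\theta|\le\Theta'-\eta$. Use the slopes $\theta\pm\eta$ before time $s$ and the slope $\theta$ after it. This gives
\[
\av{X_s=x}\le\exp\bigl(S'-(\eta-\ve)|\bar x|/\sigma\bigr)\quad\text{for all }s,x,\qquad\|S'\|_k\le C\sqrt W\sigma.
\]
Since $\log n\le\sigma$, it follows that $W(\Theta'-\eta)\le M^2+C\sqrt{W(\Theta')}/\eta$. (If $\ve>\eta/2$ this inequality is trivial.) Iterating along $\Theta'=\Theta+(1-2^{-j})/4$ gives $W(\Theta)\le CM^2$, and all the claims follow.
\end{proof}

Write $\mu_\sigma:=\mu([p-1/\sigma,p+1/\sigma])$. If $n\mu_\sigma\le\ell$ and $n\le\ell^3$, then by \eqref{gap2} the lemma applies with $\Theta=1/4$ and $M=C$. As in \cite{wa}, Bessel's inequality gives
\[
C\ell\ge\var\,\phi^0_{0,n}(0)\ge c\sum_{s,x}\pp(X_s=x)^2\ge cn/\ell.
\]
So $n=\lfloor\ell^3\rfloor$ is impossible. Thus $\mu_\sigma>0$, and the condition $n\le\ell^3$ follows from $n\mu_\sigma\le\ell$.

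\section{Curvature bounds}\label{curv}

\begin{prop}\label{doubling}
For large $\sigma$, uniformly for $p$ in compact sets, $\mu_{\sigma/2}\le C\mu_\sigma$.
\end{prop}
\begin{proof}
Let $n:=\lfloor\ell/\mu_\sigma\rfloor$ and write $\phi=\phi^0$. Lemma \ref{self} applies up to time $n$.

\emph{Step 1: for each $\ve$ there is $\ve'$ such that $e_t(p)\le\ve\sigma$ for $t\le\ve'n$.} Suppose that $e_t(p)>\ve\sigma$. Then $\phi_{0,t}(0)\le-\ve\sigma/2$ with probability at least $c_\ve$. By \eqref{subg} and Harris' inequality, $\phi_{0,t}\le-\ve\sigma/4$ on all of $[-R\ell,R\ell]$ with probability at least $c_{\ve,R}$.

Let $f$ be $\phi_{0,mt}(0)$ restricted to paths with $|\bar\gamma|\le R\ell$, where $mt\le n$ and $R$ is a large constant. Then $\pp(f\ge-C\sigma)\ge1/2$ and $\pp(f\le-m\ve\sigma/4)\ge c_{\ve,m}$. By Lemma \ref{reflect}, $\pp(f\ge(m\ve/4-3C)\sigma)\ge c'_{\ve,m}$. If $t/n$ is small, this event is likely to occur in one of $\lfloor n/mt\rfloor$ disjoint time intervals. For large $m$ this contradicts the bound on the supremum in Lemma \ref{self}.

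\emph{Step 2: fast crossings are costly.} Choose $R$ so that, with probability $1-10^{-4}$, a flat polymer of any given duration $\le n$ has displacement at most $R\ell$ and has $\hat L\ge-R\sigma$ between its endpoints. We require this in both directions of time. Let $t:=\lfloor\ve'n\rfloor$. Let $\Gamma_i$ be the maximum of $\hat L(x,s;y,s')$ over $0\le s<s'\le t$, with $\bar x=8Ri\ell$ and $\bar y=8R(i+1)\ell$. We claim that for any $A$, if $\ve$ is small then $\pp(\Gamma_i\ge-A\sigma)\le1/100$.

Suppose not, with $i=0$. Stop at the first time $s'$ at which such a crossing ends, and extend it to time $t$ by the flat polymer, which is independent of the past. Then do the same backward in time. With probability at least $0.009$ we find $x,y$ with $|\bar x|\le R\ell$, $\bar y\ge7R\ell$ and $\hat L(x,0;y,t)\ge-(A+2R)\sigma$. Apply \eqref{tp} to these endpoints and those of the flat polymer started at $2R\ell$. With probability at least $0.008$, this gives $\hat L(2R\ell,0;y,t)\ge-(A+C)\sigma$ while that polymer ends below $y-\ell$. By \eqref{star} this contradicts Step 1.

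\emph{Step 3.} Apply the maximal ergodic inequality in $i$, on both sides of the origin. With probability at least $3/4$, the following hold for every $m$. At least half of the first $m$ crossing values are below $-A\sigma$. The suprema of $\phi$ over starting points on each of the first $m+1$ levels add up to at most $C(m+1)\sigma$.

Cut a path when it first passes each level. Each cut costs $O(\log n)$ in free energy. So the paths that end between levels $m$ and $m+1$ contribute at most $C(m+1)\sigma-mA\sigma/2$ to $\phi$. Taking $A$ large, we see that the medians of $\phi^\theta_{0,s}(0)$ are at most $C\sigma$ for $s\le t$ and $|\theta|\le10$. They are at least $-C\sigma$ by Jensen's inequality.

By Lemma \ref{self} the means are $O(\sigma)$ for $|\theta|\le5$. Then \eqref{gap1} gives $e_t(p\pm4/\sigma)\le C\sigma$, and hence $t\nabla^2_{4/\sigma}H(p)\le C\sigma$. Therefore $t\mu_{\sigma/2}\le C\ell$.
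\end{proof}

Thus $\mu$ is locally doubling. For small intervals $I\subset I'$, it follows that $\mu(I)/\mu(I')$ lies between $c(|I|/|I'|)^C$ and $C(|I|/|I'|)^c$. In particular $H$ is strictly convex and $C^1$. Define $\sigma_n=\sigma_n(p)$ and $\ell_n$ by $n\mu_{\sigma_n}=\sigma_n^2=\ell_n$. Then
\begin{equation}\label{scales}
c(n/t)^c\le\ell_n/\ell_t\le C(n/t)^{1-c}\qquad(C\le t\le n).
\end{equation}
\emph{In units of scale $n$}, time is measured in multiples of $n$, the coordinate $\bar x$ in multiples of $\ell_n$, and free energy, centered as in $\hat L$, in multiples of $\sigma_n$. Let $\cl_n$ be $\hat L$ in these units. Summing over polynomially many times and positions then costs $o(1)$.

\begin{prop}\label{bounds}
In units of scale $n$, the following hold for every $k$ and all large $n$.
\begin{itemize}
\item[(a)] For $\theta\ge1$ and $\alpha>0$ there is $Y$ with $\|Y\|_k\le C_{k,\alpha}\theta^C$ such that $\cl_n(x,s;y,t)\le Y(1+|x|)^\alpha-\theta|y-x|$ for all $x,y$ and $0\le s\le t\le3$.
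\item[(b)] Let $t\in[1/2,3]$. Then $\|\cl_n(0,0;0,t)\|_k\le C_k$. Moving $x$ or $y$ by $r$ within $[-R,R]$, where $R\ge2$, changes $\cl_n(x,0;y,t)$ by at most $C_k(\sqrt r+R^Cr)$ in $L^k$.
\item[(c)] For bounded $x,y$, changing $t$ by $r$ changes it by at most $C_kr^c$ in $L^k$.
\end{itemize}
\end{prop}
\begin{proof}
By doubling and \eqref{gap2}, Lemma \ref{self} applies with $M=C\Theta^C$. A union bound over unit intervals of $x$ gives (a).

For (b) we use the comparison method of \cite{cp}, in lattice units. Let $q:=p+\theta/\sigma_n$. By doubling,
\[
\ell_n(q)\le\max\{\ell_n,\,n\mu([q-1/\sigma_n,q+1/\sigma_n])\}\le C\theta^{-c}\,n(H'(q)-H'(p)).
\]
Apply Lemma \ref{self} at slope $q$. For $R^C\le\theta\le c\sigma_n$, the flat polymer of slope $q$ from $x$ has $\av{X_{tn}\ge y}\ge1/2$, except with probability $O(\theta^{-\infty})$. In that case \eqref{tp} gives, for $x'>x$,
\[
\hat L(x',0;y,tn)-\hat L(x,0;y,tn)\le f^q_{0,tn}(x')-f^q_{0,tn}(x)+\theta(x'-x)/\sigma_n+\log2.
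\]
For larger $\theta$ the Lipschitz bound does as well. Together with \eqref{subg} and the symmetric inequalities, this bounds the increments. The value at $(0,0)$ is then bounded by comparing it with the value at the endpoint of the flat polymer.

For (c), split the paths at the earlier time. Use (a) and (b) at scale $rn$ for the short piece, and at scale $n$ for the long piece.
\end{proof}

So $\cl_n$ is tight. We record three more consequences. First, by (a) at scale $\eta n$, with probability $1-O(\eta^\infty)$,
\begin{equation}\label{short}
\cl_n(x,s;y,t)\le\eta^c(1+|x|)^{1/4}-\eta^{-c}|y-x|\qquad(0\le s\le t\le3,\ t-s\le\eta).
\end{equation}
Second, for a time interval $I$ define
\[
U_I:=\sup\{\cl_n(x,s;y,t)-|x|+\theta|y-x|:\ x,y\in\rr,\ s\le t\text{ in }I\}.
\]
Suppose that the data are at most $M(1+|x|)$, that $\theta=2M+10$, and that $U_I\le M'$ for $I=[0,1],[1,2],[2,3]$. Cut a path at a visit to $[-A,A]$ and at its farthest point. This shows that
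\begin{equation}\label{confine}
\text{the paths that visit $[-A,A]$ and leave $[-R,R]$ have free energy}\le C_{M,M',A}-R.
\end{equation}
Third, call a random variable \emph{stable} if the following holds. Replace the weights in one time interval $[i\eta,(i+3)\eta]$ by those of a fixed independent copy. Then the maximum over $i$ of the resulting change tends to $0$ in probability, as $n\to\infty$ and then $\eta\to0$. By equicontinuity and \eqref{short}, $\cl_n$ is stable, uniformly on compact sets. Hence so are $U_I$ and the rescaled increments of $B^p$.

\begin{lmm}\label{walls}
Fix $A,w,t,b>0$. In units of scale $n$, each of the following has probability bounded below as $n\to\infty$.
\begin{itemize}
\item[(i)] (A wall.) The paths in $[-A,A]$ over $[0,t]$ have free energy at most $-b$.
\item[(ii)] (A good tube.) The paths in $[-w,w]$ over $[0,t]$ have free energy at least $b$.
\end{itemize}
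\end{lmm}
\begin{proof}
By Proposition \ref{bounds} and \eqref{star}, $e_m(p)\ge c\sigma_m$. Argue as in Step 1 above, in each of $t/\eta$ slabs. With probability bounded below, the free energy in (i) is at most $-ct\sigma_{\eta n}/(\eta\sigma_n)$. This is below $-b$ for small $\eta$.

For (ii), join points of the axis at time spacing $\eta$. By Proposition \ref{bounds}(b) and \eqref{short}, the free energy in the tube is at least $-C_{w,t}$ with probability $1/2$. Now apply (i) and Lemma \ref{reflect}.
\end{proof}

\section{Coalescence}\label{coal}

We continue in rescaled units. Seen from an intermediate time, a pair has initial data $F_1,F_2$, and $F_2-F_1$ is nondecreasing by \eqref{tp}.

\begin{lmm}\label{tie}
Consider independent polymers $X,Y$ on $[0,1]$, with deterministic data $(F_1,\tilde F)$ and $(F_2,\tilde F)$ that are at most $M(1+|x|)$. Let $f_1,f_2$ be their free energies, and let $\Delta$ be the oscillation of $F_2-F_1$ on $[-M,M]$. The probability that $|f_1|,|f_2|\le M$, and that $X,Y$ stay in $[-M,M]$ without meeting, is at most
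\[
C_M(\Delta\wedge1)\,\pp(f_1,f_2\le M+2)+o(1).
\]
\end{lmm}
\begin{proof}
Write $\sigma=\sigma_n$. We may assume that $\sigma^{-1/2}\le\Delta\le1/6$. Let $Z:=e^{\sigma f_1}$. Let $Z'$ be the part of $Z$ that comes from paths in $[-M,M]$ sharing no site with $X$. Given $\omega$ and $X$, the probability that $Y$ is such a path is at most $e^{\Delta\sigma}Z'/(Z\av{|X_0|\le M})$. So up to probability $o(1)$, our event implies $Z'\ge e^{-2\Delta\sigma}Z$.

Let $u$ be an independent standard exponential variable divided by $Z$. Up to probability $o(1)$, our event implies
\[
|\log u|\le(M+1)\sigma,\qquad f_2\le M,\qquad-3\Delta<\sigma^{-1}\log(uZ')\le\Delta.
\]
Condition on $X$, on $u$, on the weights along $X$ and outside $[-M,M]$, and on the event $f_2\le M$. The law of the remaining weights is the product law tilted by $e^{-uZ}1_{\{f_2\le M\}}$. This factor is decreasing and log-concave. By Pr\'ekopa's theorem, the conditional distribution function $g$ of $\sigma^{-1}\log(uZ')$ is log-concave. By Harris' inequality and Lemma \ref{walls}(i), $g(-1)\ge c_M$. Therefore
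\[
g(\Delta)-g(-3\Delta)\le\log g(\Delta)-\log g(-3\Delta)\le8\Delta\log(1/c_M).
\]
Finally, $|\log u|\le(M+1)\sigma$ implies $f_1\le M+2$, up to probability $o(1)$.
\end{proof}

Fix a large constant $C_0$. For a profile $F$, let $N(F)$ be the least $N\ge1$ such that
\[
-N(1+|x|)^{C_0}\le F(x)-F(0)\le N(1+|x|)\quad\text{for all }x.
\]
For the profile of a point source at a time distance of order one, and for $B^p$, all moments of $N(F)$ are bounded.

\begin{lmm}\label{tame}
Let $F'$ be obtained by evolving a deterministic $F$ for a time in $[1/2,2]$ at scale $n$, and then passing to units of scale $2^{-K}n$. There is $\ve_0>0$ such that, for large $n$, $\|N(F')\|_k\le C_k$ if $N(F)\le2^{2\ve_0K}$. In all cases $\|N(F')\|_k\le C_kN(F)^C$.
\end{lmm}
\begin{proof}
Work first at scale $n$, and use Proposition \ref{bounds} with $\theta=N(F)+2$. It gives a random $R$ with $\|R\|_k\le C_kN(F)^C$ and two properties. First, $N(F')\le R$ at scale $n$. Second, starting points outside $[-R,R]$ contribute less than half of the partition function at any $|y|\le1$. For such $y$, by \eqref{tp}, the increments of $F'$ lie between those of the profiles from the sources $\pm R$, up to $o(1)$.

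Passing to the smaller scale preserves a bound $\sqrt r$ and multiplies slopes by at most $C2^{-cK}$. Let $c_1$ be small and $\ve_0$ smaller still. If $N(F)\le2^{2\ve_0K}$, then $R\le2^{c_1K}$ except with probability $O((2^K)^{-\infty})$, and Proposition \ref{bounds}(b) gives the claim. On the exceptional event, and for larger $N(F)$, use the crude bound $N(F')\le C2^{CK}R$.
\end{proof}

From now on a \emph{stationary pair} has fixed rescaled starting points and terminal data $B^{p+\theta/\sigma_n}$, with $\theta$ fixed.

\begin{lmm}\label{merge}
Consider a stationary pair, or a pair ending at a fixed point at time $1$.
\begin{itemize}
\item[(i)] If the starting points are at distance $w$, then $\tau\to0$ in probability as $n\to\infty$ and then $w\to0$.
\item[(ii)] For fixed distinct starting points, $\tau$ is tight in $(0,\infty)$ in the first case and in $(0,1)$ in the second.
\end{itemize}
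\end{lmm}
\begin{proof}
For (i), apply Lemma \ref{tie} on $[\delta/2,\delta]$. The other conditions in it hold with high probability for large $M$, and $\Delta\to0$ with $w$ by equicontinuity.

In (ii), small values of $\tau$ are excluded by \eqref{short}. Large values are excluded by (i) at a larger scale and at the slope $p+\theta/\sigma_n$. To exclude values near $1$, apply Lemma \ref{tie} on $[1-2\delta,1-\delta]$ at scale $\delta n$. By Lemma \ref{tame} and \eqref{confine}, $M$ can be chosen independently of $\delta$. By \eqref{tp} and translation invariance, $\ee\cl_n(0,0;y,t)$ is concave in $y$, hence locally Lipschitz. Since $F_2-F_1$ is monotone, this gives $\ee\Delta\le C_M\sigma_{\delta n}/\sigma_n$, which tends to $0$ with $\delta$.
\end{proof}

For a stationary pair, let $I_j$ be the dyadic interval of length $2^{-j}$ that contains $\tau$. Let $I_j^+$ be its union with its two neighbors. Pass to units of scale $2^{-j}n$. Translate time so that $I_j^+=[0,3]$, and translate space by an integer so that $X_\tau\in[0,1)$. The choice of $I_j$ and of this integer is the \emph{cell} of the meeting. Normalize the data $F_1,F_2,\tilde F$ of the slab $[0,3]$ to vanish at $0$. Call $j$ \emph{good} if the following hold.
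\begin{itemize}
\item $N(F_1),N(F_2),N(\tilde F)\le M$, and $\tilde F$ evolved back to time $1$ is at most $M(1+|x|)$.
\item Both free energies lie in $[-M,M]$, and both paths stay in $[-M,M]$ during $[0,3]$.
\item In units of scale $n$, $\tau\le M$ and $|X_\tau|\le M$.
\end{itemize}

\begin{lmm}\label{good}
For each $\ve$ there is $M$ such that $\limsup_m\limsup_n\frac1m\sum_{j\le m}\pp(j\text{ is not good})\le\ve$.
\end{lmm}
\begin{proof}
By Lemma \ref{merge} we may restrict the meeting point to a compact subset of $(0,\infty)\times\rr$. This set meets at most $C4^m$ cells of level $m$. Fix one of them, and with it the intervals $I_j^+$ and a spatial origin. We show that, except with probability $C5^{-m}$, the environment is regular around this cell at all but $C\ve m$ levels. Bounded values of $j$ may be ignored.

Let $N_j$ be the largest of the three values of $N$ at level $j$. By Lemma \ref{tame} it has bounded moments, so we may assume that all $N_j\le2^{\ve_0\ve m/4}$. Call $(i,j]$ bad if $j-i\ge K$, $N_i\le2^{2\ve_0(j-i)}$ and $N_j>2^{\ve_0(j-i)}$. Given the environment outside $I_i^+$, this has probability at most $\beta^{j-i}$, where $\beta\to0$ as $K\to\infty$. It is decided by the environment outside $I_j^+$.

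Suppose that $j\ge\ve m$ and $N_j>2^{\ve_0K}$. Then one of the intervals between consecutive points $j-(2^r-1)K$, $r\ge0$, is bad, and $j$ lies in its threefold enlargement. If there are $\ve m$ such $j$, there are disjoint bad intervals of total length at least $\ve m/9$. This has probability at most $4^m\beta^{\ve m/9}$, which is small enough for large $K$.

Next take $\theta=2^{\ve_0K+1}+20$. For $i<m$ the set $I_i^+\setminus I_{i+1}^+$ consists of two intervals; for $i=m$ use $I_m^+$ itself. In units of level $i$, let $Y_i$ bound the variable of Proposition \ref{bounds}(a) for these intervals, with $\alpha=1/4$. Let it also bound the absolute value of the free energy across each of them from $0$ to $0$. The $Y_i$ are independent, with bounded moments.

The number of $j$ such that $Y_i>M'2^{c(i-j)}$ for some $i\ge j$ is at most $\sum_i\lceil c^{-1}\log_2^+(Y_i/M')\rceil$. For large $M'$ this is at most $\ve m$, except with probability $5^{-m}$. For the remaining $j$, sum the bounds over $i\ge j$ using \eqref{scales}, with $c$ small. This bounds $U_{[0,3]}$ from above and the free energy from $(0,0)$ to $(0,3)$ from below.

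Both paths of the pair pass near the origin. So at the levels where both sets of bounds hold, \eqref{confine} gives goodness with probability $1-o(1)$.
\end{proof}

\section{Proof that the stationary profile is Brownian}\label{brown}

Work on $[0,3]$ in units of scale $n$. Let $F_1,F_2,\tilde F$ be deterministic data of a pair, vanishing at $0$ and with $N\le M$. Let $f_1,f_2$ be the free energies. Let $\Delta$ be the minimum of $1$ and the oscillation of $F_2-F_1$ on $[-M,M]$, and put
\[
\pi:=\Delta\cdot\pp(f_1,f_2\le M+2).
\]
With $a:=M+2$, the \emph{reference pair} runs from $\pm a$ at time $1$ to $0$ at time $2$. Let $k^{\mathrm{ref}}$ be its expected mark, which does not depend on the data.

\begin{lmm}\label{doeblin}
Given $M$ and $\ve$ there is $c_*>0$ with the following property. For each $\delta>0$, all large $n$ and all data with $\pi\ge4\delta$, there is a function $\Omega\in[0,1]$ of the weights in $[0,3]$ such that
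\[
\ee[\Omega;\,1<\tau\le2]\ge c_*\pi/2,\qquad\bigl|\ee[\Omega(\kappa-k^{\mathrm{ref}});\,1<\tau\le2]\bigr|\le C\ve c_*\pi.
\]
Here $C$ does not depend on $M$ or $\ve$. The variable $\Omega$ is stable, uniformly in the data, and it vanishes unless $\av{|X_2|\le1/3}>1/2$.
\end{lmm}
\begin{proof}
\emph{Step 1: the middle slab.} By Lemma \ref{merge}(ii), the reference pair meets in $(1+s,2-2s)$ with probability $1-\ve$, for some $s>0$. Consider polymers on $[1,2]$ that start within $w$ of $a$ and end within $w$ of $0$, and look at their laws on $[1+s,2-s]$. By Lemma \ref{merge}(i) and its time reversal, the two extreme laws are within $\ve$ in expected total variation if $w$ is small. Every other law is stochastically below the upper one, and by \eqref{tp} has an increasing density with respect to the lower one. So it is at least as close to the lower one as the upper one is. The same holds at $-a$.

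Choose $M_1$ so that, with probability $1-\ve$, we have $U_{[1,2]}\le M_1$ and $\cl_n\ge-M_1$ between these windows. The \emph{room} is $(1,2]\times[-A,A]$, where $A$ is large and will be fixed below. Call the room \emph{regular} if $\pp(U_{[1,2]}\le M_1\mid\text{room})\ge1/2$, and the free energies between points of the windows, restricted to the room, are at least $-M_1-1$. By \eqref{confine} the room is regular with probability $1-C\ve$.

Let $V_\pm$ be the set of paths within $w$ of $\pm a$ at time $1$ and within $w$ of $0$ at time $2$. Let $g_1$ be the free energy of $V_-$ minus that of its complement, with data $F_1$. Define $g_2$ in the same way with $V_+$ and $F_2$. Writing $[r]:=(r\vee0)\wedge1$, let
\[
\Psi:=[g_1/\delta]\,[g_2/\delta]\,[M_1+1-U_{[1,2]}],\qquad\psi:=\ee[\Psi\mid\text{room}].
\]
We will show that
\begin{equation}\label{minor}
\psi\ge c_*\pi\quad\text{whenever the room is regular.}
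\end{equation}

Granting this, put $\Omega:=\Psi\min\{1,c_*\pi/\psi\}$. Stability passes from $\Psi$ to $\psi$ by Jensen's inequality, and so to $\Omega$. Under $\Omega\,d\pp$, the law of the room is at most $c_*\pi$ times its usual law, with equality on regular rooms. If the room is regular and $U_{[1,2]}\le M_1+1$, then polymers between the windows stay well inside the room. So, by Lemma \ref{markcont}, the room determines the quenched reference mark and the above total variation distances up to $o(1)$. If also $\Psi>0$, then $X\in V_-$ and $Y\in V_+$ with quenched probability $1-o(1)$. Lemma \ref{markcont} now gives both estimates.

\emph{Step 2: corridors.} Condition on a regular room. The route $R_\pm$ is the set of paths that stay within $w$ of $\pm a$ during $[0,1]$, in the room during $[1,2]$, and within $w$ of $0$ during $[2,3]$. Let $f_i^\pm$ be its free energy with data $F_i$. Let $D$ be the event that $U_{[1,2]}\le M_1$ and that, for both data, the paths that visit $[-A,A]$ and lie in neither route have free energy at most $M+3$. This event is decreasing and convex. We claim that
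\begin{equation}\label{routes}
\pp\bigl(D,\ f_1^-,f_2^-\ge M+6,\ f_1^-\le C_1,\ 0<f_1^+-f_1^-\le C_1,\ U_{[2,3]}\le C_1\bigr)\ge c,
\end{equation}
with constants depending only on $M$ and $\ve$.

Inside each of the three corridors take a tube of half-width $w/4$. Require the left tube to have free energy at least $0$, and the left corridor at most a large constant. Then require the right tube to be so good that $f_1^+>f_1^-$. Require the last tube to be so good that $f_i^-\ge M+6$. By Lemma \ref{walls}(ii), all this has probability at least some $c_1>0$.

Choose $M_2$ so that $U_{[0,1]},U_{[2,3]}\le M_2$ except with probability $c_1/4$. This gives the upper bounds in \eqref{routes}. By \eqref{confine}, choose $A$ so that the paths that follow the corridors but leave the room have free energy at most $M$. Then choose $A'$ so that the same holds for the paths that visit $[-A,A]$ and leave $[-A',A']$. Next, by \eqref{short}, choose $\eta$ so that, except with probability $c_1/4$, the same holds for the paths in $[-A',A']$ that move by $w/2$ within time $\eta$ in $[0,1]$ or $[2,3]$.

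Every remaining path outside the routes avoids the tubes throughout some interval $[i\eta,(i+1)\eta]$ in $[0,1]\cup[2,3]$. In each such interval impose a deep wall on the paths in $[-A',A']$ that avoid the tubes. Given the weights in the tubes and the room, all our requirements are decreasing events. Harris' inequality and Lemma \ref{walls}(i) prove \eqref{routes}.

\emph{Step 3: balance.} Condition further on the weights in the left corridor and in the last corridor. They determine $f_i^-$. The function $g(r):=\pp(D,\ f_1^+-f_1^-\le r)$ is then log-concave. With probability bounded below, the event in \eqref{routes} has conditional probability at least $c/2$. In that case $g(C_1)-g(0)\ge c/2$. Adding a wall across the right corridor and using Harris' inequality, we also get $g(-1)\ge c'$. By concavity of $\log g$,
\[
g(-\Delta/3)-g(-2\Delta/3)\ge g(-1)\,\frac\Delta3\cdot\frac{\log g(C_1)-\log g(0)}{C_1}\ge c''\Delta.
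\]
Let $E$ be the event that $f_1^+-f_1^-\in(-2\Delta/3,-\Delta/3]$ and $f_1^-,f_2^-\ge M+6$. We have shown that $\pp(D\cap E\mid\text{room})\ge c_*\Delta$. The two routes start on opposite sides of $[-M,M]$, so on $E$ we have $f_2^+-f_2^-\ge\Delta/3$.

Finally let $D'$ be the event that the paths avoiding $[-A,A]$ have free energy at most $M+2$, for both data. It is decreasing, it is independent of the weights in $[-A,A]$, and $\pp(D')\ge\pp(f_1,f_2\le M+2)$. Those weights determine $E$. Conditioning on them and using Harris' inequality gives $\pp(D\cap E\cap D'\mid\text{room})\ge c_*\pi$. On this event $\Psi=1$, which proves \eqref{minor}.
\end{proof}

Let $k_n$ be the expected mark of the stationary pair started at $0$ and $1$, with $\theta=0$. By Proposition \ref{ibp}, $c\le k_n\le C$.

\begin{prop}\label{bm}
Suppose that $k_n\to\bar k$ along a subsequence. Then for each $\theta$, the increments of $B^{p+\theta/\sigma_n}(0,x)-px$, in units of scale $n$, converge to Brownian motion with variance $2\bar k$ and drift $\theta$.
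\end{prop}
\begin{proof}
Fix a stationary pair. Let $\kappa^{(j)}$ be the conditional expectation of its mark given $I_j$, the weights outside $I_j^+$, and the increments of the stationary field after $I_j^+$. This is a bounded martingale in $j$. Pass to a subsequence on which all its first and second moments converge. Then $d_j:=\lim_{j'}\lim_n\|\kappa^{(j')}-\kappa^{(j)}\|_2$ tends to $0$ as $j\to\infty$.

Fix $\ve$, take $M$ from Lemma \ref{good}, and fix $j$ and $\delta$. There are finitely many cells $Q$ in which $j$ can be good. For each of them, the environment outside the slab determines the number $\pi_Q$. It also determines the value $u_Q$ taken by $\kappa^{(j)}$ when $\tau$ lies in the time interval $I_Q$ of $Q$. Call $Q$ active if its data satisfy $N\le M$, $\pi_Q\ge4\delta$ and $|u_Q-k^{\mathrm{ref}}|>4C\ve$. Here $k^{\mathrm{ref}}$ and $C$ come from Lemma \ref{doeblin} at scale $2^{-j}n$. Put
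\[
\Sigma:=\sum_{Q\text{ active}}1_{\{\tau\in I_Q\}}\,\Omega_Q\,\sgn(u_Q-k^{\mathrm{ref}}).
\]
At most one term is nonzero, so $|\Sigma|\le1$. By Lemma \ref{doeblin},
\[
\ee[\Sigma(\kappa^{(j)}-\kappa)]\ge C\ve c_*\,\ee\sum_{Q\text{ active}}\pi_Q.
\]
By stability, resampling the weights in $I_{j'}^+$ hardly changes $\Sigma$ when $j'$ is large. After this resampling $\Sigma$ is orthogonal to $\kappa-\kappa^{(j')}$. So the left side has upper limit at most $d_j$.

On the other hand, apply Lemma \ref{tie} to the first third of the slab. Given the outside, the probability that the meeting has cell $Q$ and $j$ is good is at most $C_M\pi_Q+o(1)$. Letting $\delta\to0$, we conclude that
\[
\limsup_n\pp\bigl(j\text{ is good},\ |\kappa^{(j)}-k^{\mathrm{ref}}|>4C\ve\bigr)\le C_{M,\ve}\,d_j.
\]
By Lemma \ref{good} there are arbitrarily large $j$ with $\liminf_n\ee|\kappa^{(j)}-k^{\mathrm{ref}}|\le C'\ve$. This can be arranged for two stationary pairs at once, with the same $M$, the same $j$ and the same values of $n$.

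Since $\var\,\kappa^{(j)}$ increases with $j$ and $\ve$ is arbitrary, $\var\,\kappa^{(j)}\to0$ for each $j$. Comparing with the pair that defines $k_n$ gives $\ee\kappa\to\bar k$. Resampling $I_j^+$ once more, we get $\ee[(\kappa-\bar k)S]\to0$ for every bounded stable $S$.

Now let $G$ be a limit of the rescaled profile with its drift removed; tightness follows from \eqref{subg}. Take $\Phi=\exp(i\sum\lambda_jG(y_j))$ with $\sum\lambda_j=0$. Sum \eqref{steineq} over the lattice points in a rescaled interval $[b,b']$. By bounded convergence,
\[
\ee[(G(b')-G(b))\Phi]=\bar k\sum_ji\lambda_j\,\ee\Phi\int_b^{b'}\sgn(y_j-x)\,dx.
\]
These are the differential equations for the characteristic function of Brownian increments with variance $2\bar k$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

Let $\ch_n(\theta):=n\sigma_n^{-1}(H(p+\theta/\sigma_n)-H(p)-v\theta/\sigma_n)$. Pass to a subsequence on which $\cl_n\to\cl$ in law, $k_n\to\bar k$ and $\ch_n\to\ch$. The measure $\ch''$ is doubling and gives mass $1$ to $[-1,1]$. Moreover $\sigma_{\eta n}/\sigma_n\to\sigma(\eta)$, where $\eta\,\ch''([-1/\sigma(\eta),1/\sigma(\eta)])=\sigma(\eta)^2$.

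Write $\cl_tf(x):=\max_y(\cl(x,0;y,t)+f(y))$. The limit $\cl$ is continuous and translation invariant. It has independent increments, which compose by maximization, and it satisfies Proposition \ref{bounds} at every scale. Let $B$ be a Brownian motion with variance $2\bar k$ and drift $\theta$, independent of $\cl$. By Proposition \ref{bm},
\begin{equation}\label{inv}
\cl_tB\text{ has the same increments in law as }B,\qquad\ee[\cl_tB(0)-B(0)]=t\ch(\theta).
\end{equation}

\begin{lmm}\label{quad}
$\ch(\theta)=\theta^2/4$.
\end{lmm}
\begin{proof}
Let $B$ have no drift, and let $X^\theta$ maximize $\cl(0,0;y,\eta)+B(y)+\theta y$. By \eqref{inv}, $\ee[X^1-X^{-1}]=\eta$. Pass to units of scale $\eta$, in which the two drifts are $\pm\sigma(\eta)$. With probability $1/2$, the profile $\cl(0,0;\cdot,\eta)$ is at most $C-|y|$ everywhere and at least $-C$ on $[-2,3]$.

Let $m_-,m_0,m_+$ be the maxima without drift over $(-\infty,0]$, $[0,1]$ and $[1,\infty)$. Force $B$ to have a peak of height about $10C$ on each side, and keep its bridge on $[0,1]$ small. The value $B(1)$ remains free and has a Gaussian density. So with probability at least $c\sigma(\eta)$ we have $|m_+-m_-|<\sigma(\eta)$ and $m_0<m_\pm-1$. On this event $X^1\ge1$ and $X^{-1}\le0$. Returning to the original units, we get $\sigma(\eta)^3\le C\eta$.

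Let $h:=\eta^{0.6}$, and let $S$ be the maximum of $\cl(0,0;y,\eta)+B(y)$ over $|y|\le h$. Then $\|S\|_2\le C\eta^{1/3}$. For bounded $\theta$, the mean of $S$ under drift $\theta$ is $\eta\ch(\theta)+O(\eta^\infty)$. By the Cameron--Martin formula, the third derivative of this mean in $\theta$ is $O(\eta^{1/3}h^{3/2})=o(\eta)$. Letting $\eta\to0$ shows that $\ch$ is a quadratic polynomial. The normalizations identify it.
\end{proof}

Since the subsequence was arbitrary, $\sigma_n$ is regularly varying with index $1/3$. Proposition \ref{bm} at the scales $n$ and $tn$ shows that $k_n$ is slowly varying. Define
\[
a_n:=k_n^{2/3}\sigma_n,\qquad b_n:=k_n^{1/3}\ell_n,
\]
and rescale $\cl$ accordingly. Then \eqref{inv} holds with variance $2$ and $\ch(\theta)=\theta^2/4$.

Fix a small $\ve$ and let $h:=\eta^{2/3-\ve}$. Consider paths of duration $\eta$ started in $[-1/\eta,1/\eta]$. By Proposition \ref{bounds}(a), except with probability $O(\eta^\infty)$, those that move by $h/30$ have free energy at most $-c\eta^{1/3-\ve}$. So we have \emph{locality}: the restrictions of $\cl(x,0;y,\eta)\vee(-\eta^{1/3-0.9\ve})$ to intervals of $x$ at mutual distance $h/10$ are independent, up to $O(\eta^\infty)$ in total variation. With the same error, $\cl_\eta B(x)$ can be computed from this truncated kernel and from $B$ on $[x-h/10,x+h/10]$.

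The directed landscape has all of these properties. The bounds are in \cite[Section 10]{dov}, and \eqref{inv} is the Brownian invariance of the KPZ fixed point \cite{mqr} together with shear invariance. Locality follows as above from the convergence of exponential last-passage percolation and its geodesics \cite{dv}.

We need one more fact about $\cl^*$. Let $\mathbf B$ be the $\sigma$-finite law of Brownian motion plus a constant distributed according to Lebesgue measure. Under $\mathbf B$,
\begin{equation}\label{rev}
(B,\ \cl^*_tB)\quad\text{and}\quad(-\cl^*_t(-B),\ B)\quad\text{have the same law}.
\end{equation}
Indeed, the stationary TASEP height function at density $1/2$, reversed in time, evolves as its own negative, and TASEP converges to the KPZ fixed point \cite{mqr}.

\begin{lmm}\label{bridge}
Let $-1/(2\eta)\le b\le b'\le1/(2\eta)$ and $B':=\cl_\eta B$. Put $U:=B'(b)-B(b-h)$ and $V:=B(b'+h)-B'(b')$, and let $W$ be the increments of $B'$ on $[b,b']$. Replacing $\cl$ by $\cl^*$ changes the law of $(U,W,V)$ by $O(\eta^\infty)$ in total variation.
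\end{lmm}
\begin{proof}
Write $\approx$ for equality up to $O(\eta^\infty)$, and $\varphi$ for characteristic functions. Let $U':=B(b-h)-B'(b-2h)$ and $V':=B'(b'+2h)-B(b'+h)$. They have the laws of $V$ and $U$ respectively. By locality we may treat $U'$, $(U,W,V)$ and $V'$ as independent. By \eqref{inv}, $U'+U$, $W$ and $V+V'$ are independent Brownian increments. Hence $\varphi_U(\lambda)\varphi_V(\lambda)\approx e^{-2h\lambda^2}$, and for $|f|\le1$,
\[
\varphi_V(\lambda)\varphi_U(\lambda')\,\ee[f(W)e^{i\lambda U+i\lambda'V}]\approx e^{-2h(\lambda^2+\lambda'^2)}\,\ee f(W).
\]
Fix $A$ and let $K^2:=A\log(1/\eta)/h$. For $|\lambda|,|\lambda'|\le K$ we may divide, and get
\[
\ee[f(W)e^{i\lambda U+i\lambda'V}]\approx\varphi_U(\lambda)\varphi_V(\lambda')\,\ee f(W).
\]
The localized $U$ and $V$ contain independent Gaussian summands of variance $h$. So this transform is at most $e^{-h(\lambda^2+\lambda'^2)/2}$ everywhere. Since $A$ is arbitrary, Fourier inversion shows that $U,W,V$ are independent up to $O(\eta^\infty)$. It also shows that it suffices to determine $\varphi_U$ on $[-K,K]$.

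Take $b=b'$, so that $S:=U+V=B(b+h)-B(b-h)$. The function $m(z):=\ee[Ue^{zS-2hz^2}]$ is entire, and it is bounded by $\eta^{-CA}$ for $|z|\le2K$. For real $z$ the tilt gives $B$ the drift $2z$. So by \eqref{inv} and locality, $m(z)\approx2hz+\eta z^2$ on $[-2K,2K]$. By the two-constants theorem this also holds for complex $|z|\le K$. By the independence just proved, $m(i\lambda)\approx-i\varphi_U'(\lambda)/\varphi_U(\lambda)$. Therefore $\varphi_U(\lambda)\approx\exp(-h\lambda^2-i\eta\lambda^3/3)$, for both $\cl$ and $\cl^*$.
\end{proof}

\begin{lmm}\label{exchange}
Under $\mathbf B$, the pairs $(B,\cl_tB)$ and $(B,\cl^*_tB)$ have the same law.
\end{lmm}
\begin{proof}
Take $\phi,\psi\in C_c^\infty(\rr^d)$, points $\mathbf x=(x_1,\ldots,x_d)$, and an independent shift $\zeta$ that is uniform on a small interval. With independent copies of the two fields, let
\[
\Xi(s):=\int\mathbf B(dB)\,\ee\bigl[\psi(B(\mathbf x))\,\phi(\cl_s\cl^*_{t-s}B(\mathbf x+\zeta))\bigr].
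\]
This function is continuous on $[0,t]$. It suffices to prove that $\Xi(s+\eta)-\Xi(s)=o(\eta)$, locally uniformly in $(0,t)$, and then to shrink the interval for $\zeta$.

Let $F_i:=\cl(x_i+\zeta,0;\cdot,s)$ and $G_i:=\cl^*(x_i,0;\cdot,t-s-\eta)$. Apply \eqref{rev} and integrate out the additive constant. The increment of $\Xi$ becomes $\ee[\Lambda(\mathbf a,\mathbf b)-\Lambda(\mathbf a^*,\mathbf b)]$, where
\[
a_i:=\max(F_i+\cl_\eta B),\qquad a_i^*:=\max(F_i+\cl^*_\eta B),\qquad b_i:=\max(G_i-B),
\]
and $\Lambda(\mathbf a,\mathbf b):=\int\psi(r-\mathbf b)\phi(r+\mathbf a)\,dr$ has bounded derivatives.

We ignore events of probability $O(\eta^\infty)$. Let $\vartheta:=\eta^{1/3-3\ve}$ and $R:=\eta^{-\ve'}$, with $\ve'$ much smaller than $\ve$. All maxima are attained in $[-R,R]$. There $\cl_\eta B$ and $\cl^*_\eta B$ are within $\vartheta$ of $B$. Also $B,F_i,G_i$ oscillate by at most $\vartheta$ on intervals of length $\eta^{2/3-3\ve}$.

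\emph{Step 1: making gaps.} Divide $[-R,R]$ into blocks of length $2h$, and delete each independently with probability $q$. Let $g(q)$ be $\ee\Lambda(\mathbf a,\mathbf b)$ with the maxima $a_i$ taken over the retained blocks only. Define $g^*(q)$ likewise. To find these maxima, inspect the blocks in decreasing order of value, for each $i$ in turn. An inspection that finds $k$ deleted blocks finds at most $d$ retained ones, and there are at most $C(k+1)^d$ such inspections. So every derivative of $g$ and $g^*$ is bounded on $[0,1/2]$, uniformly in $\eta$. Thus for each $m$,
\[
g(0)=\sum_{j=1}^m(-1)^{j+1}\binom mj\,g(j\eta^\ve)+O(\eta^{m\ve}),
\]
and the same holds for $g^*$. It is therefore enough to show that $g(q)-g^*(q)=o(\eta)$ for $q=j\eta^\ve$.

For such $q$, the centers of the deleted blocks, together with $\pm(R+h)$, form a grid. We may assume that its cells, and the runs of deleted blocks, are shorter than $\eta^{2/3-3\ve}$.

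\emph{Step 2: coupling.} Condition on $F$, $G$, the grid, and the values of $B$ on the grid. By locality the cells are independent. By Lemma \ref{bridge}, the two evolved profiles have the same conditional law on the retained part of each cell.

Let $b_i^0$ be the maximum of $G_i-B$ over the grid. Call a cell exposed if $G_i-B\ge b_i^0-3\vartheta$ at one of its ends, for some $i$. The exposed cells determine $\mathbf b$. In exposed cells use the same $B$ for both evolutions. In the other cells couple the evolved profiles to be equal. Then $\mathbf b$ is the same for both, and $\ee\Lambda(\mathbf a,\mathbf b^0)=\ee\Lambda(\mathbf a^*,\mathbf b^0)$. Since $\mathbf a-\mathbf a^*$ and $\mathbf b-\mathbf b^0$ are $O(\vartheta)$,
\[
|g(q)-g^*(q)|\le C\vartheta^2\,\pp(\mathbf a\ne\mathbf a^*)+O(\eta^\infty).
\]
If $\mathbf a\ne\mathbf a^*$, then in one of the two copies some grid point $y$ is within $C\vartheta$ of maximizing both $F_i+B$ and $G_{i'}-B$, for some $i$ and $i'$.

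\emph{Step 3: two near-maxima rarely coincide.} Given $\zeta$, denote the probabilities of these two events by $P(y-\zeta)$ and $P'(y)$. The first event is decreasing in $B-B(y)$ and the second is increasing. Brownian motion is positively associated and $F,G$ are independent. So the intersection has probability at most $P(y-\zeta)P'(y)$.

Add to $B$ a tent of height $2C\vartheta$ and half-width $\vartheta^2$ at a near-maximizer $y$. This brings every maximizer within $\vartheta^2$ of $y$, and the tent has bounded Cameron--Martin norm. By H\"older's inequality, $P(y)$ is at most $C$ times the $(1-\ve)$th power of the probability of the latter event. The same holds for $P'$. Hence $\ee P(y-\zeta)\le C\vartheta^{2-2\ve}$, and the sum of $P'(y)$ over all possible grid points is at most $CR\vartheta^{2-2\ve}/h$. So $\pp(\mathbf a\ne\mathbf a^*)\le\eta^{2/3-C\ve}$, and $|g(q)-g^*(q)|\le\eta^{4/3-C\ve}=o(\eta)$.
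\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{tw}]
By Lemma \ref{exchange}, $\cl_tf$ and $\cl_t^*f$ have the same law for $\mathbf B$-almost every $f$. Any bounded continuous function is a locally uniform limit of such $f$ with a common linear bound. So the laws agree for bounded continuous $f$. By decreasing limits, they agree for $f$ that equals $-\infty$ outside a finite set.

Dauvergne and Zhang \cite{dz} prove the following. Consider random operators $\mathcal K_{s,t}$ on such functions that are independent over disjoint time intervals and commute with constants. Suppose that $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$, and that each $\mathcal K_{s,t}f$ has the law of the KPZ fixed point started from $f$ at time $t-s$. Then the operators are given by maximization against a directed landscape.

This applies to the time reversal of $\cl$. The law of $\cl^*$ is invariant under time reversal, so every subsequential limit is the directed landscape. The claims about $H$ were proved in Section \ref{curv}.

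The moments in the corollary converge by Proposition \ref{bounds}(b). The upper bound on the wandering follows from Proposition \ref{bounds}(a) and (b), by cutting the path at its farthest point. The lower bound holds because the geodesic of $\cl^*$ from $(0,0)$ to $(0,1)$ is almost surely not at $0$ at time $1/2$.
\end{proof}

\end{document}
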